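\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\wt}{\widetilde}
\newcommand{\detFK}{{\det}_{\mathrm{FK}}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\tor}{tor}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\coker}{coker}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
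\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Mirrors and torsion growth]{Mirrors and torsion growth in covers of hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finite covers of a fixed closed hyperbolic $3$-manifold which converge to $\HH^3$ in the sense of Benjamini--Schramm, and whose analytic torsion divided by the volume tends to $0$ instead of $1/6\pi$. This disproves a conjecture of Brock and Dunfield. We also show that every closed hyperbolic $3$-manifold whose commensurator contains a reflection has a tower of covers with injectivity radius tending to infinity and subexponential growth of homological torsion.

In both cases we insert mirrors along a small part of the manifold, which opens up the closed orbits of a transfer operator.
\end{abstract}

\maketitle

\section{Introduction}

A closed oriented hyperbolic $3$-manifold $M$ has a homological torsion and an analytic torsion,
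$$
\tor(M)=\log|\Tors H_1(M;\ZZ)|,\qquad
\tau(M)=\frac12\sum_{j=0}^3(-1)^j\,j\,\log{\det}'\Delta_j ,
$$
where ${\det}'\Delta_j$ is the regularized determinant of the Laplacian on $j$-forms. For a rational homology sphere they differ by $\log\vol(M)$. The $L^2$-analogue of $\tau(M)$ equals $\vol(M)/6\pi$. Since normalized Betti numbers of covers converge to $L^2$-Betti numbers \cite{Lu94}, one expects
\begin{equation}\label{eq:expected}
\frac{\tor(M_i)}{\vol(M_i)}\longrightarrow\frac1{6\pi}
\qquad\text{and}\qquad
\frac{\tau(M_i)}{\vol(M_i)}\longrightarrow\frac1{6\pi}
\end{equation}
for finite covers $M_i\to M$ which approach $\HH^3$. There are two geometric meanings of ``approach''. The strong one is that the injectivity radius $\inj(M_i)$ tends to infinity. The weak one is \emph{Benjamini--Schramm convergence}: for every $R$, the points where the injectivity radius is below $R$ fill a proportion of $M_i$ which tends to $0$.

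The first limit in \eqref{eq:expected} was conjectured by Bergeron and Venkatesh \cite{BV} for congruence towers and by L\"uck for towers of regular covers, see \cite{Lu16}. L\^e \cite{Le18} proved that the upper limit is at most $1/6\pi$ for all Benjamini--Schramm convergent sequences of covers. For strongly acyclic coefficients, the analogue of the second limit holds for all such sequences \cite{BV,7s}. Brock and Dunfield \cite{BD} built integral homology spheres which converge to $\HH^3$ in the weak sense, but their construction does not produce covers of one manifold. They conjectured \cite[\S1]{BD} that the second limit in \eqref{eq:expected} holds for every Benjamini--Schramm convergent sequence of covers of a fixed closed hyperbolic $3$-manifold.

We show that neither limit follows from convergence of the covers to $\HH^3$.

\begin{definition}
A hyperbolic manifold $\Gamma\backslash\HH^3$ has a \emph{hidden mirror} if there is a reflection $r$ in a plane of $\HH^3$ such that $\Gamma\cap r\Gamma r$ has finite index in $\Gamma$.
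\end{definition}

This includes every arithmetic manifold containing an immersed closed totally geodesic surface, and many non-arithmetic ones (Example \ref{ex:mirrors}). Our first result concerns homological torsion.

\begin{theorem}\label{theo:tower}
Let $M$ be a closed oriented hyperbolic $3$-manifold with a hidden mirror. There is a tower of connected finite covers $M\leftarrow M_1\leftarrow M_2\leftarrow\cdots$ such that
$$
\inj(M_i)\longrightarrow\infty
\qquad\text{and}\qquad
\frac{\tor(M_i)}{\vol(M_i)}\longrightarrow0 .
$$
Moreover, every connected finite cover of $M$ is covered by some $M_i$.
\end{theorem}

This alone does not contradict the conjecture of Brock and Dunfield, since regulators could make up for the missing torsion. Our second result does.

\begin{theorem}\label{theo:analytic}
There are a closed oriented hyperbolic $3$-manifold $X$ and connected finite covers $X_i\to X$, converging to $\HH^3$ in the sense of Benjamini--Schramm, such that
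$$
\frac{\tau(X_i)}{\vol(X_i)}\longrightarrow0
\qquad\text{and}\qquad
\frac{\tor(X_i)}{\vol(X_i)}\longrightarrow0 .
$$
\end{theorem}

The manifold $X$ is glued from $16$ copies of L\"obell's right-angled polyhedron with $14$ faces. To our knowledge, these are the first sequences of covers of a fixed closed hyperbolic $3$-manifold which converge to $\HH^3$ and for which \eqref{eq:expected} is proved to fail. Our constructions do not produce regular covers or congruence covers, and we do not settle the conjectures in those two cases.

\medbreak

Theorem \ref{theo:analytic} has a consequence for the zeta functions of B\'enard, Chaubet, Dang and Schick \cite{BCDS}. For a triangulation $\mathscr T$ of a closed $3$-manifold, they write the combinatorial Laplacian on $2$-chains as $\Delta_2=5\Id-T$, where $T$ is the transfer operator of a signed walk. It follows that
\begin{equation}\label{eq:zeta}
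\zeta_{\mathscr T}(z)=\det(\Id-zT)=\prod_\gamma\bigl(1-\varepsilon_\gamma z^{|\gamma|}\bigr)
\end{equation}
for small $z$, where $\gamma$ runs over the primitive closed orbits of the walk and $\varepsilon_\gamma=\pm1$. This polynomial vanishes to order $b_1$ at $z=1/5$. Let $\zeta^*_{\mathscr T}$ be the value of $(1-5z)^{-b_1}\zeta_{\mathscr T}(z)$ at that point. On the universal cover put $\zeta^{(2)}(z)=\detFK(\Id-zT)$, using the Fuglede--Kadison determinant.

\begin{corollary}\label{cor:zeta}
Let $\mathscr T$ be a smooth triangulation of $X$, let $\mathscr T_i$ be its lift to $X_i$, and let $d_i$ be the degree of $X_i\to X$. Then $\zeta_{\mathscr T_i}(z)^{1/d_i}\to\zeta^{(2)}(z)$ for $0<z<1/5$, whereas
$$
(\zeta^*_{\mathscr T_i})^{1/d_i}\longrightarrow e^{-\vol(X)/3\pi}\,\zeta^{(2)}(1/5).
$$
\end{corollary}

The determinant in \eqref{eq:zeta} is made of closed orbits, and long orbits can be destroyed by changing a very small part of the manifold. A mirror is such a change: it imposes a boundary condition without leaving the class of covers of a closed manifold.

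In Theorem \ref{theo:tower} the analogue of the transfer operator is the monodromy of a fibration. Only those of its eigenvalues which do not feel the mirror contribute to torsion, and we bound their number by a Betti number whose $L^2$-version vanishes. In Theorem \ref{theo:analytic} we arrange mirrors along the sides of a large box. Almost all of the chain complex then splits into pieces on which a gradient flow runs across the box and is absorbed, so that no closed orbit is left.

\medbreak

Several other ideas are borrowed. The height functions in the second construction are those of Jankiewicz, Norin and Wise \cite{JNW}, based on Bestvina--Brady Morse theory \cite{BB}. The splitting of the chain complex is an instance of Davis's formula for reflection groups \cite{Da}. The trade-off between torsion and regulators is studied in \cite{BSV}, and the experiments in \cite{BD} already indicated that a positive Betti number can lower the torsion. Doubling was used by Gir\~ao \cite{Gi} to build towers of positive rank gradient. Those towers have trivial intersection, a condition which controls the geometry near one point only. Finally, Avramidi, Okun and Schreve \cite{AOS} found aspherical manifolds of higher dimension with more torsion than the $L^2$-torsion predicts.

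\subsection*{Organization of the paper}
In \S\ref{sec:prelim} we collect estimates for regulators and state the theorems that we quote. Theorem \ref{theo:tower} is proved in \S\ref{sec:tower}. Theorem \ref{theo:analytic} and Corollary \ref{cor:zeta} are proved in \S\ref{sec:analytic}, which is independent of \S\ref{sec:tower}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Torsion and regulators}
Let $C$ be a finite chain complex of finitely generated free abelian groups with given bases, which we declare orthonormal. We write ${\det}'\partial_j$ for the product of the non-zero singular values of $\partial_j\colon C_j\to C_{j-1}$, and
$$
\tau(C)=\sum_j(-1)^j\log{\det}'\partial_j .
$$
Real homology carries the quotient norm of cycles modulo boundaries. The \emph{regulator} $\reg_j(C)$ is the covolume of the image of integral homology in $H_j(C\otimes\RR)$.

\begin{lemma}\label{lem:reg}
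We have
\begin{equation}\label{eq:CM}
\tau(C)=\sum_j(-1)^j\bigl(\log\reg_j(C)-\log|\Tors H_j(C)|\bigr).
\end{equation}
If $C$ has total rank $\nu$ and all $\partial_j$ have norm at most $K\geqslant1$, then $\log|\Tors H_j(C)|$ and $|\log\reg_j(C)|$ are at most $\nu\log K$.
\end{lemma}

\begin{proof}
Let $z_j$ be the covolume of the lattice of $j$-cycles, and $\beta_j$ that of the saturation of the lattice of $j$-boundaries. Their squares are positive integers, and $\reg_j(C)=z_j/\beta_j$. The orthogonal projection of $C_{j+1}$ to $(\ker\partial_{j+1})^\perp$ has covolume $1/z_{j+1}$. It is mapped bijectively onto the $j$-boundaries, which have covolume $|\Tors H_j(C)|\,\beta_j$. Hence
$$
{\det}'\partial_{j+1}=|\Tors H_j(C)|\cdot\beta_j\cdot z_{j+1}.
$$
This gives \eqref{eq:CM}. The three factors are at least $1$ and their product is at most $K^\nu$, which gives the bounds.
\end{proof}

For a closed Riemannian manifold $M$, define $\reg_j(M)$ in the same way, using the norm dual to the $L^2$-norm of harmonic forms. The Cheeger--M\"uller theorem \cite{Ch,Mu} says that \eqref{eq:CM} holds with $\tau(M)$, $\reg_j(M)$ and $H_j(M;\ZZ)$. The following comparison is standard.

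\begin{lemma}\label{lem:compare}
Let $X$ be a closed hyperbolic manifold with a smooth triangulation or a tiling by convex polyhedra. There is a constant $K$ such that for every finite cover $M\to X$, with the lifted cell structure,
$$
|\log\reg_j(M)-\log\reg_j(C_*(M))|\leqslant K\,b_j(M).
$$
\end{lemma}

\begin{proof}
It suffices to show that the two norms on $H^j(M;\RR)$ are equivalent, uniformly in $M$. By elliptic regularity, the integral of a harmonic form over a cell is bounded by a constant times its $L^2$-norm on the unit neighbourhood of the cell. Summing squares gives one inequality. Conversely, Whitney forms (on the barycentric subdivision, in the polyhedral case) turn a cocycle into a cohomologous closed form by a local rule lifted from $X$. This rule is uniformly bounded, and the harmonic representative minimizes the $L^2$-norm.
\end{proof}

\subsection{Covers and $L^2$-invariants}
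We refer to \cite{Lu02} for $L^2$-Betti numbers. They are computed on the universal cover of each component, and do not change under induction along an injective homomorphism. For a compact surface $\Sigma$, let $\chi_-(\Sigma)$ be the sum of $\max(0,-\chi)$ over its components. We use four known results.

\begin{theorem}[Agol \cite{Ag}]\label{theo:agol}
A closed hyperbolic $3$-manifold has a finite cover which fibers over the circle. Every finitely generated subgroup of its fundamental group is separable.
\end{theorem}

\begin{theorem}[L\"uck \cite{Lu94}]\label{theo:lueck}
Let $(N,R)$ be a finite CW pair with $N$ connected. Let $(N_i,R_i)$ be the covers, of degrees $d_i$, given by a decreasing sequence of finite index normal subgroups of $\pi_1(N)$ with trivial intersection. Then $b_j(N_i,R_i)/d_i\to b_j^{(2)}(N,R)$.
\end{theorem}

\begin{theorem}[L\^e \cite{Le14}, Raimbault \cite{Ra}]\label{theo:mahler}
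Let $A$ be a matrix of rank $\rho$ over $\ZZ[t^{\pm1}]$, and let $D$ be the greatest common divisor of its $\rho\times\rho$ minors. Then
$$
\lim_{k\to\infty}\frac1k\log\bigl|\Tors_\ZZ\bigl(\coker A\otimes\ZZ[t]/(t^k-1)\bigr)\bigr|
=\mathrm m(D):=\int_0^1\log|D(e^{2\pi i\theta})|\,d\theta .
$$
\end{theorem}

A \emph{sutured manifold} is here a compact oriented $3$-manifold $Q$ with $\partial Q=R_-\cup\gamma\cup R_+$, where $\gamma$ is a union of annuli, each joining $R_-$ to $R_+$. It is \emph{balanced} if $\chi(R_-)=\chi(R_+)$. It is \emph{taut} if $Q$ is irreducible, and the surfaces $R_\pm$ are incompressible and minimize $\chi_-$ among embedded surfaces in their class in $H_2(Q,\gamma)$.

\begin{theorem}[Herrmann \cite{He}]\label{theo:herrmann}
Let $Q$ be a connected, balanced, taut sutured manifold with infinite fundamental group, such that all components of $\gamma$ and $R_\pm$ are $\pi_1$-injective. Then $b_j^{(2)}(Q,R_-)=0$ for all $j$.
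\end{theorem}

\section{Homological torsion in towers}\label{sec:tower}

\subsection{Manifolds with geodesic boundary}
The purpose of this subsection is to prove the following.

\begin{proposition}\label{prop:boundary}
Let $M$ be a closed oriented hyperbolic $3$-manifold which fibers over the circle. Let $S\subset M$ be a closed, connected, embedded, two-sided totally geodesic surface, and let $W$ be $M$ cut open along $S$. For every $\epsilon>0$, some component of $W$ has a connected finite regular cover $W'$ with
$$
\log|\Tors H_1(W';\ZZ)|\leqslant\epsilon\vol(W').
$$
\end{proposition}

Let $F$ be a connected fiber and $\varphi\colon\pi_1(M)\to\ZZ$ the dual class. The restriction of $\varphi$ to $\pi_1(S)$ is non-zero. Otherwise $\pi_1(S)$ would have finite index in the normal subgroup $\pi_1(F)$, and its limit set would not be a circle. Both surfaces are incompressible. So after an isotopy of the fibration, $F$ is transverse to $S$ and every circle of $F\cap S$ is essential in $M$.

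Let $\wt M=F\times\RR$ be the infinite cyclic cover. Let $\wt W\to W$ be the induced $\ZZ$-cover, which may be disconnected, and let $g\colon\wt W\to\RR$ be the height function. For an integer $n\geqslant1$, put
$$
F_0=g^{-1}(0),\qquad F_n=g^{-1}(n),\qquad N=g^{-1}[0,n],\qquad R=F_0\sqcup F_n .
$$
Both $F_0$ and $F_n$ are copies of $F$ cut along $F\cap S$. They have no disc components, so $\chi_-(R)=2\chi_-(F)$.

Choose a decreasing sequence of finite index normal subgroups of $\pi_1(M)$ with trivial intersection, starting with $\pi_1(M)$. Let $M^i\to M$ be the corresponding covers and $d_i$ their degrees. For any space $Z$ mapping to $M$, we denote by $Z^i\to Z$ the pulled back cover of degree $d_i$.

Every component of $W$ has boundary, so $W$ collapses to a $2$-complex. We lift this complex to $\wt W^i$ and let $A_i$ be the matrix of $\partial_2$ over $\ZZ[t^{\pm1}]$. Let $D_i$ be the polynomial attached to $A_i$ in Theorem \ref{theo:mahler}, normalized so that $D_i\in\ZZ[t]$ and $D_i(0)\neq0$.

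\begin{lemma}\label{lem:roots}
The map $A_i$ is injective, and $\mathrm m(D_i)\leqslant K\deg D_i$ with $K$ independent of $i$.
\end{lemma}

\begin{proof}
Let $\Bbbk$ be a field, let $\lambda\in\Bbbk^\times$, and let $\Bbbk_\lambda$ be the local system with holonomy $\lambda^\varphi$. Then $\ker A_i(\lambda)=H_2(W^i;\Bbbk_\lambda)$. Viewing $W^i$ as the complement of a collar of $S^i$, we get an exact sequence
$$
H_2(S^i;\Bbbk_\lambda)\longrightarrow H_2(W^i;\Bbbk_\lambda)\longrightarrow H_2(M^i;\Bbbk_\lambda).
$$
The left term vanishes unless $\lambda$ is a root of unity, because $\varphi$ is non-zero on each component of $S^i$. The manifold $M^i$ is the mapping torus of a lift $h_i\colon F^i\to F^i$ of the monodromy $h$. By the Wang sequence, the right term vanishes unless $\lambda$ is an eigenvalue of $h_i^{\pm1}$ on $H_*(F^i;\Bbbk)$.

Take first $\Bbbk=\mathbb F_p(t)$ and $\lambda=t$. We find that $A_i$ is injective modulo every prime $p$. So $A_i$ is injective and $D_i$ is primitive.

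Take next $\Bbbk=\CC$. Every root of $D_i$ is then a root of unity or an eigenvalue of $h_i^{\pm1}$ on $H_1(F^i;\CC)$. In particular it is an algebraic integer, so $\pm D_i$ is monic by Gauss's lemma. If $h^{\pm1}$ are $e^K$-Lipschitz, then so are $h_i^{\pm1}$, and all roots have modulus at most $e^K$. Jensen's formula gives the bound.
\end{proof}

\begin{lemma}\label{lem:degree}
For every $n\geqslant1$ we have $\deg D_i\leqslant b_2(N^i,R^i)$.
\end{lemma}

\begin{proof}
We use rational coefficients. The degree of $D_i$ is the dimension of the $\QQ[t^{\pm1}]$-torsion submodule $U$ of $H_1(\wt W^i)$. Let $B_-$ and $B_+$ be the parts of $\wt W^i$ where $g\leqslant0$ and $g\geqslant n$. Since $U$ has finite dimension, it is carried by a compact set. Since $tU=U$, it is carried by every translate of that set. So $U$ lies in the images of both $H_1(B_-)$ and $H_1(B_+)$.

The intersection of these two images is a quotient of the kernel of
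$$
H_1(B_-)\oplus H_1(B_+)\longrightarrow H_1(\wt W^i).
$$
This kernel is in turn a quotient of $H_2(\wt W^i,B_-\cup B_+)=H_2(N^i,R^i)$.
\end{proof}

We will show that $b_2^{(2)}(N,R)=0$ for large $n$. The geometric reason is that a surface of bounded complexity cannot join the two ends of $N$ in an essential way.

\begin{lemma}\label{lem:surfaces}
If $n$ is large enough, the following holds. Let $\Sigma$ be a compact oriented surface, and let $u\colon\Sigma\to\wt W$ be a map which restricts to an orientation preserving homeomorphism from $\partial\Sigma$ to $\partial F_n\sqcup-\partial F_0$. Then $\chi_-(\Sigma)\geqslant2\chi_-(F)$.
\end{lemma}

\begin{proof}
Suppose that $\chi_-(\Sigma)<2\chi_-(F)$, and discard the closed components of $\Sigma$. The number of boundary circles does not depend on $n$. So $\Sigma$ has one of finitely many topological types, and has a triangulation with at most $\nu$ triangles, where $\nu$ does not depend on $n$.

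The closed geodesics homotopic to the circles of $\partial F_0$ lie in $g^{-1}[-a,a]$ for some $a$. Those for $\partial F_n$ then lie in $g^{-1}[n-a,n+a]$. Homotope $u$ so that $\partial\Sigma$ maps to these geodesics, and straighten the triangles. This is possible because $\wt W$ has totally geodesic boundary. We obtain a piecewise smooth map $u'$ of area at most $\pi\nu$.

Let $L$ be the Lipschitz constant of $g$. By the coarea inequality and Sard's theorem, there is $s\in(a,n-a)$ such that $(g\circ u')^{-1}(s)$ is a disjoint union of circles whose images have total length at most $2L\pi\nu/(n-2a)$. For large $n$ this is less than the systole of $M$. The components of $\wt W$ are $\pi_1$-injective in $M$, so these circles are null-homotopic in $\wt W$. They separate the two parts of $\partial\Sigma$.

Return to the map $u$. Cut $\Sigma$ along the circles, cap them off with discs, and discard closed components. This does not increase $\chi_-$. We get two oriented surfaces $\Sigma_0$ and $\Sigma_n$ mapping to $\wt W$, with boundaries $-\partial F_0$ and $\partial F_n$. Neither has a disc component, since the boundary circles are essential.

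By Lemma \ref{lem:roots} for the trivial cover, $H_2(\wt W;\ZZ)=0$. So the cycle $\Sigma_n-F_n$ bounds. The circles of $\partial F_n$ are identified in pairs in $\wt M$. Gluing $\Sigma_n$ accordingly gives a closed oriented surface with the same $\chi_-$, and it maps to $\wt M\simeq F$ with degree one. Hence $\chi_-(\Sigma_n)\geqslant\chi_-(F)$, by monotonicity of simplicial volume. The same holds for $\Sigma_0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:L2}
If $n$ is as in Lemma \ref{lem:surfaces}, then $b_2(N^i,R^i)/d_i\to0$.
\end{lemma}

\begin{proof}
The manifold $N$ is obtained by cutting $F\times[0,n]$ along its intersection with the preimage of $S$. This intersection is a non-empty surface without closed components, since $\varphi$ is non-zero on $\pi_1(S)$. Its boundary circles are essential, so its components are $\pi_1$-injective and are not discs. It follows that each component of $N$ is irreducible, is $\pi_1$-injective in $M$, and meets both $R$ and $V=\overline{\partial N\setminus R}$.

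Let $Q=N\cup_V\bar N$ be the double of $N$ along $V$. It is irreducible, because $V$ is incompressible. We make it a sutured manifold by taking for $\gamma$ a neighbourhood of $\partial R$ in $\partial Q$, for $R_-$ the rest of $R$, and for $R_+$ the mirror image of $R_-$. Every component of $Q$ is balanced, by symmetry. The folding retraction $Q\to N$ shows that the components of $N$, $R_\pm$ and $\gamma$ are $\pi_1$-injective in $Q$. In particular every component of $Q$ has infinite fundamental group.

We claim that $Q$ is taut. Let $(\Sigma,\partial\Sigma)\subset(Q,\gamma)$ represent the class of $R_-$. Cap off the boundary circles which are inessential in $\gamma$. There are now no disc components. Then glue oppositely oriented boundary circles in pairs, until one circle is left in each annulus. Neither operation increases $\chi_-$. After folding, and up to homotopy and a global change of orientation, we have a map as in Lemma \ref{lem:surfaces}. Hence $\chi_-(\Sigma)\geqslant2\chi_-(F)=\chi_-(R_-)$. So $R_-$ is minimizing, and therefore minimizing in each component of $Q$. The same is true of $R_+$ by symmetry.

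Theorem \ref{theo:herrmann} gives $b_2^{(2)}(Q,R)=0$. Also $b_3^{(2)}(Q,N)=0$, because each component of $\bar N$ has boundary outside $V$, and so collapses relative to $V$ to a $2$-complex. The exact sequence of the triple $(Q,N,R)$ now gives $b_2^{(2)}(N,R)=0$. Each component of $N$ is $\pi_1$-injective in $M$, so Theorem \ref{theo:lueck} applies to it. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:boundary}]
By Lemmas \ref{lem:roots}, \ref{lem:degree} and \ref{lem:L2}, we can fix $i$ with $\mathrm m(D_i)<\epsilon\,d_i\vol(W)$. Let $W^{i,k}=\wt W^i/k\ZZ$, a regular cover of $W$ of degree $kd_i$. The torsion of its first homology is the torsion of the cokernel of $\partial_2$. So Theorem \ref{theo:mahler} gives
$$
\log|\Tors H_1(W^{i,k};\ZZ)|<\epsilon\vol(W^{i,k})
$$
for large $k$. Both sides are additive over components, so the inequality holds for some component $W'$.
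\end{proof}

\subsection{Doubling}
We now return to closed manifolds.

\begin{lemma}\label{lem:double}
Let $DW'$ be the double of a compact oriented $3$-manifold $W'$. Then $|\Tors H_1(DW';\ZZ)|=|\Tors H_1(W';\ZZ)|^2$.
\end{lemma}

\begin{proof}
The double retracts onto $W'$, so $H_1(DW')\cong H_1(W')\oplus H_1(W',\partial W')$ by excision. The second summand is isomorphic to $H^2(W')$, whose torsion subgroup is isomorphic to that of $H_1(W')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:tower}]
Write $M=\Gamma\backslash\HH^3$, and let $r$ be a hidden mirror with fixed plane $\Pi$. The group $\Gamma_0=\Gamma\cap r\Gamma r$ is normalized by $r$, so $\Lambda=\langle\Gamma_0,r\rangle$ is a cocompact lattice. We first show that every connected finite cover $M_*$ of $M$ has connected finite covers with $\tor/\vol$ arbitrarily small.

The image of $\Pi$ in $\Gamma_0\backslash\HH^3$ is a component of the fixed set of an isometric involution, hence a closed surface. So the stabilizer of $\Pi$ in $\Gamma_0$ is finitely generated, and so is its subgroup of index at most two which preserves the sides of $\Pi$. The latter is separable by Theorem \ref{theo:agol}. Using also the first part of that theorem, we find a finite index normal subgroup $\Gamma'$ of $\Lambda$, contained in $\pi_1(M_*)$, such that $M'=\Gamma'\backslash\HH^3$ fibers and no element of $\Gamma'$ exchanges the two sides of $\Pi$.

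The reflection $r$ induces an involution $\iota$ of $M'$. The image $S$ of $\Pi$ is a two-sided component of its fixed set. Apply Proposition \ref{prop:boundary} to $(M',S)$, and let $p\colon W'\to M'$ be the natural map. Define $DW'\to M'$ as $p$ on one half and $\iota\circ p$ on the other. Since $\iota$ fixes $S$ and exchanges its sides, this map is a local isometry, hence a finite covering. By Lemma \ref{lem:double}, $\tor(DW')\leqslant\epsilon\vol(DW')$, as required.

Now enumerate the connected finite covers of $M$, and put $M_0=M$. Given $M_{i-1}$, let $M_*$ be a common cover of $M_{i-1}$ and of the $i$-th cover in the list. Let $M_i$ be a cover of $M_*$ with $\tor(M_i)\leqslant\vol(M_i)/i$. By residual finiteness, $\inj(M_i)\to\infty$.
\end{proof}

\section{Analytic torsion}\label{sec:analytic}

\subsection{A coloured polyhedron}
Let $P\subset\HH^3$ be the compact right-angled L\"obell polyhedron with two hexagonal and twelve pentagonal facets, see \cite{Ve}. Call the hexagons $o_0,o_1$ and the pentagons $x_j$, with $j\in\ZZ/12$. The neighbours of $x_j$ are $x_{j\pm1}$, $x_{j\pm2}$ and $o_{j\bmod2}$.

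We give each facet $a$ a colour $c(a)\in\{0,1,2,3\}$, by $c(x_j)=j\bmod3$ and $c(o_0)=c(o_1)=3$. Adjacent facets have different colours. We also give it a sign: $\varepsilon(a)=1$ for
$$
a\in\{o_0,\ x_0,\ x_1,\ x_2,\ x_4,\ x_9,\ x_{11}\},
$$
and $\varepsilon(a)=-1$ otherwise. Each colour occurs with both signs. The next lemma says that these data form a legal system in the sense of \cite{JNW}.

\begin{lemma}\label{lem:disc}
For every $\eta\in\{\pm1\}^4$, the union of the facets $a$ with $\eta_{c(a)}\varepsilon(a)=1$ is a disc.
\end{lemma}

\begin{proof}
Let $U$ be this set of facets. It contains exactly one member of each of the pairs
$$
\{o_0,o_1\},\qquad\{x_j,x_{j+3}\}\ \ (j\text{ even}),\qquad\{x_j,x_{j+6}\}\ \ (\text{all }j),
$$
since the two members have the same colour and opposite signs. We show that any such set is connected. The symmetry $x_j\mapsto x_{3-j}$, $o_0\leftrightarrow o_1$ preserves the list of pairs, so we may assume $o_0\in U$.

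The pentagons of even index touch $o_0$. Let $x_j\in U$ with $j$ odd. As $x_{j+6}\notin U$, the path $x_j,x_{j+2},\dots$ stays in $U$ until it reaches some $x_k\in U$ with $x_{k+2}\notin U$. Then $x_{k-1}\in U$, and this facet touches both $x_k$ and $o_0$. So $U$ is connected, and so is its complement. Since $P$ is simple, both unions are subsurfaces of the sphere $\partial P$. Hence they are discs.
\end{proof}

Let $\Gamma$ be the group generated by the reflections $s_a$ in the facets of $P$. Its defining relations are $s_a^2=1$, and $s_as_b=s_bs_a$ for adjacent $a,b$. A finite right $\Gamma$-set $\Omega$ determines the orbifold cover
$$
P(\Omega)=(\Omega\times P)/\sim,\qquad(\omega,x)\sim(\omega s_a,x)\quad\text{for }x\in a,
$$
which is tiled by the \emph{chambers} $\{\omega\}\times P$. Put $X=P((\ZZ/2)^4)$, where $s_a$ adds $1$ to the coordinate $c(a)$. The kernel of this action is torsion-free and preserves orientation. So $X$ is a closed connected orientable hyperbolic manifold.

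\subsection{The covers}
Let $\Gamma$ act on $\ZZ^4$ as follows. The generator $s_a$ changes only the coordinate $c=c(a)$, by
$$
h_c\longmapsto h_c+\varepsilon(a)(-1)^{h_c}.
$$
Fix a finite quotient $G$ of $\Gamma$ and integers $n,m\geqslant2$, and let $B=\{1,\dots,n\}^4$. We let $\Gamma$ act on $G\times B$ by
$$
(g,h)s_a=\begin{cases}(gs_a,hs_a)&\text{if }hs_a\in B,\\(g,h)&\text{otherwise.}\end{cases}
$$
The relations hold because the choice of case depends only on $h_{c(a)}$, and adjacent facets have different colours.

Let $\Omega$ be an orbit and put $Y=P(\Omega)$. For each colour $c$, let $Y_c^-$ be the union of the facets $\{(g,h)\}\times a$ with $(hs_a)_c=0$, and let $Y_c^+$ be the union of those with $(hs_a)_c=n+1$. These eight subcomplexes are the mirrors of $Y$. We have $Y_c^-\cap Y_c^+=\emptyset$, because facets of one colour are disjoint. Each mirror is non-empty, because every colour occurs with both signs.

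On $\ZZ/2m$ consider the two involutions $\sigma^\pm(y)=y\pm(-1)^y$. We extend the action to $\Omega\times(\ZZ/2m)^4$. If the facet $\{\omega\}\times a$ lies in $Y_c^\pm$, then $s_a$ acts on $(\omega,y)$ by applying $\sigma^\pm$ to $y_c$. Otherwise it leaves $y$ unchanged. The relations hold for the same reason as before. Put
$$
Z=P\bigl(\Omega\times(\ZZ/2m)^4\bigr).
$$
Thus $Z$ consists of $(2m)^4$ copies of $Y$ glued along their mirrors. It is connected, since $Y$ is connected, has all eight mirrors, and $\sigma^\pm$ generate a transitive group. The map $(g,h,y)\mapsto h+y\bmod2$ is equivariant, so $Z$ is a finite cover of $X$.

For a set $J$ of mirrors, we write $Y_J$ for their union.

\begin{lemma}\label{lem:acyclic}
If $J$ contains exactly one mirror of each colour, then $H_*(Y,Y_J;\ZZ)=0$.
\end{lemma}

\begin{proof}
Write $J=\{Y_c^{\theta_c}\}$ with $\theta_c=\pm1$, and put $\ell(h)=-\sum_c\theta_ch_c$. Call a facet $a$ of the chamber $(g,h)$ \emph{descending} if $\ell(hs_a)<\ell(h)$. This means that $\theta_c(-1)^{h_c}\varepsilon(a)=1$ for $c=c(a)$. By Lemma \ref{lem:disc}, the descending facets of a chamber form a disc.

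Build $Y$ from $Y_J$ by adding the chambers in order of non-decreasing $\ell$. A descending facet lies in an earlier chamber or in $Y_J$. Now let $e$ be a cell of the chamber which lies in no descending facet. Then $e$ is not contained in $Y_J$. The other chambers containing $e$ are reached by crossing some of the facets that contain $e$. These facets have distinct colours, so each crossing increases $\ell$.

Therefore each chamber, a ball, is attached along exactly its descending disc. This does not change the homology.
\end{proof}

\begin{proposition}\label{prop:estimate}
There is a constant $K$, independent of $G$, $n$, $m$ and $\Omega$, such that
$$
\sum_jb_j(Z)+\tor(Z)+|\tau(Z)|\leqslant K\,\frac{\log m}m\,\vol(Z).
$$
\end{proposition}

\begin{proof}
Let $A$ be the free abelian group with basis $(e_y)_{y\in\ZZ/2m}$, and let $E^\pm$ be the subgroup spanned by the vectors
$$
u_j^\pm=e_{2j}-e_{2j\pm1},\qquad0\leqslant j<m .
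$$
For a cell $e$ of $Y$, put $A_c(e)=A/E^\pm$ if $e\subset Y_c^\pm$, and $A_c(e)=A$ if $e$ lies in no mirror of colour $c$. By construction,
\begin{equation}\label{eq:chains}
C_*(Z)=\bigoplus_{e}\ \bigotimes_{c=0}^3A_c(e),
\end{equation}
and the boundary operator is given by the incidence numbers of $Y$ and the quotient maps.

Put $v=\sum_ju_j^+=\sum_ju_j^-$. We claim that
$$
\mathcal B=\{e_0,\ v\}\cup\{u_j^+,\ u_j^-:1\leqslant j<m\}
$$
is a basis of $A$ over $\ZZ$. Indeed, $e_0,u_0^+,u_1^-,u_1^+,\dots,u_{m-1}^-,u_{m-1}^+$ is obtained from $(e_y)$ by a triangular matrix with diagonal entries $\pm1$, and $u_0^+$ can be exchanged for $v$. The subgroup $E^\pm$ is spanned by the subset $\{v,u_1^\pm,\dots,u_{m-1}^\pm\}$ of $\mathcal B$. So all quotient maps in \eqref{eq:chains} become coordinate projections, and we get an isomorphism of chain complexes over $\ZZ$,
\begin{equation}\label{eq:split}
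C_*(Z)\cong C':=\bigoplus_{\beta\in\mathcal B^4}C_*(Y,Y_{J(\beta)}),
\qquad J(\beta)=\{Y_c^\pm:\beta_c\in E^\pm\}.
\end{equation}

If no $\beta_c$ equals $e_0$ or $v$, the summand is acyclic by Lemma \ref{lem:acyclic}. There remain at most $8(2m)^3$ summands. Since $\vol(Z)=(2m)^4|\Omega|\vol(P)$, their total rank is $O(\vol(Z)/m)$. Their boundary operators have bounded norm, because each cell is incident to boundedly many cells. Lemma \ref{lem:reg} shows that $b_j(Z)$, $\tor(Z)$ and $|\log\reg_j(C')|$ are all $O(\vol(Z)/m)$.

On each of $A$ and $A/E^\pm$, the change of basis and its inverse have entries of modulus at most $2$, hence norm at most $4m$. So the isomorphism \eqref{eq:split} and its inverse have norm at most $(4m)^4$. It follows that
$$
|\log\reg_j(C_*(Z))-\log\reg_j(C')|\leqslant4\,b_j(Z)\log(4m).
$$
Lemma \ref{lem:compare} and the Cheeger--M\"uller theorem now give the bound on $\tau(Z)$.
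\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:analytic}]
For $i\geqslant2$, choose a finite quotient $G$ of $\Gamma$ in which every non-trivial element of word length at most $i$ survives. Put $n=i^2$ and $m=i$.

Call $(g,h)\in G\times B$ \emph{interior} if $i<h_c\leqslant n-i$ for all $c$. The proportion of other points is at most $8/i$. Choose an orbit $\Omega$ in which this proportion is also at most $8/i$, and let $X_i$ be the resulting manifold $Z$.

If $(g,h)$ is interior, a word of length at most $i$ applied to $(g,h,y)$ meets no mirror. It therefore multiplies $g$ by its image in $G$. So the stabilizer of $(g,h,y)$ contains no non-trivial element of length at most $i$. Since $\Gamma$ acts properly and cocompactly on $\HH^3$, the injectivity radius on these chambers tends to infinity with $i$. Thus $X_i$ converges to $\HH^3$ in the sense of Benjamini--Schramm, and Proposition \ref{prop:estimate} completes the proof.
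\end{proof}

\subsection{The zeta function}
It remains to translate the result into the language of \eqref{eq:zeta}.

\begin{proof}[Proof of Corollary \ref{cor:zeta}]
The trace of $T^k$ is a signed count of closed orbits of length $k$, so it is a sum of local terms. By Benjamini--Schramm convergence, the trace on $\mathscr T_i$ divided by $d_i$ tends to the von Neumann trace on the universal cover. The normalized spectral measures of $\Delta_2$ therefore converge weakly. For $0<z<1/5$ we have $\Id-zT=(1-5z)\Id+z\Delta_2$, and the function $\log(1-5z+z\lambda)$ is continuous for $\lambda\geqslant0$. This proves the first assertion.

We have ${\det}'\Delta_2=({\det}'\partial_2\cdot{\det}'\partial_3)^2$, and hence
\begin{equation}\label{eq:det}
\log{\det}'\Delta_2=2\tau(C_*(\mathscr T_i))+2\log{\det}'\partial_1+4\log{\det}'\partial_3 .
\end{equation}
By Lemma \ref{lem:compare} and Proposition \ref{prop:estimate}, the first term on the right is $o(d_i)$. The squares of ${\det}'\partial_1$ and ${\det}'\partial_3$ are the determinants of the Laplacians of two connected graphs, namely the $1$-skeleton and the dual $1$-skeleton. By Lyons's theorem on spanning trees \cite{Ly}, their $d_i$-th roots converge to the corresponding Fuglede--Kadison determinants.

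The identity \eqref{eq:det} also holds on the universal cover, with $\tau$ replaced by the $L^2$-torsion. With our sign convention the latter is $\vol(X)/6\pi$, see \cite[Chapter 3]{Lu02}. Hence
$$
\frac1{d_i}\log{\det}'\Delta_2\longrightarrow\log\detFK\Delta_2-\frac{\vol(X)}{3\pi}.
$$
Finally, $\zeta^*_{\mathscr T_i}={\det}'(\Delta_2/5)$ and $\zeta^{(2)}(1/5)=\detFK(\Delta_2/5)$. The normalized ranks of $\Delta_2$ converge to its von Neumann rank, because $b_2(X_i)=o(d_i)$ and $b_2^{(2)}(X)=0$. This gives the second assertion.
\end{proof}

\section{Examples and final remarks}

\begin{example}\label{ex:mirrors}
A closed hyperbolic $3$-manifold has a hidden mirror if it is commensurable with a Coxeter orbifold, or with the double of a manifold with totally geodesic boundary. An arithmetic manifold containing an immersed closed totally geodesic surface is defined by a quadratic form over a totally real field. Reflections defined over that field lie in the commensurator. So Theorem \ref{theo:tower} applies to these manifolds, and the congruence hypothesis in \cite{BV} cannot be replaced by the hypothesis $\inj(M_i)\to\infty$.
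\end{example}

\begin{example}
Both mechanisms can be seen on the operator $\Id-2T$, where $T$ is a shift. On a cycle of length $k$ there is one closed orbit, and the cokernel has order $2^k-1$. On a path of length $k$ there is no closed orbit, and the determinant is $1$. The two operators differ in a single entry. This is the situation of Lemma \ref{lem:acyclic}.

For the other mechanism, append a second row and consider the map $\binom{\Id-2T}{\Id-T}$ on the cycle. The polynomials $1-2t$ and $1-t$ are coprime, and the cokernel has no torsion at all. Lemmas \ref{lem:degree} and \ref{lem:L2} say that a geodesic boundary supplies enough additional rows to remove almost every common factor.
\end{example}

\subsection{Concluding remarks}
The covers in Theorem \ref{theo:tower} are not far from being regular. Suppose that the reflection normalizes $\pi_1(M)$. Then each $M_i\to M$ is a composition of three regular coverings: from $DW'$ to a component of $DW$, from there to $M'$ (of degree at most two), and from $M'$ to $M$. Passing to the normal core loses the retraction used in Lemma \ref{lem:double}, and we do not know the torsion of the resulting cover.

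The covers in Theorem \ref{theo:analytic} have short geodesics near the mirrors. We do not know whether the second limit in \eqref{eq:expected} holds when $\inj(M_i)\to\infty$. If it does, then by \eqref{eq:CM} the regulators in the towers of Theorem \ref{theo:tower} account for the whole of the $L^2$-torsion. We also leave open whether Theorem \ref{theo:tower} holds for manifolds without a hidden mirror.

\end{document}
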